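\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\gP}{\mathfrak P}
\newcommand{\Sel}{\on{Sel}}
\newcommand{\GL}{\on{GL}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RCov}{\on{RCov}}
\newcommand{\ep}{\epsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1}.}

\begin{document}

\title{Non-vanishing of quadratic twists in arbitrary rank}
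\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a cuspidal automorphic representation of $\GL_n$ over a function field of odd characteristic has infinitely many quadratic twists with nonzero central $L$-value, unless the root number forbids it. There is no restriction on $n$, on the size of the constant field or on the ramification, and finitely many representations can be treated at once. This is derived from a theorem on the Selmer groups of quadratic twists of an arbitrary absolutely irreducible $2$-adic representation over a global field. The same theorem shows that an abelian variety over a number field with endomorphism ring $\ZZ$ has infinitely many quadratic twists of rank at most one.
\end{abstract}

\maketitle

\section{Introduction and main results}

\sssec{} Let $\pi$ be a cuspidal representation of $\on{PGL}_2$ over a global field. Waldspurger related the central values $L(\frac12,\pi\otimes\chi)$, for quadratic characters $\chi$, to the Whittaker coefficients of forms on the metaplectic group. He also proved that these values do not all vanish unless the root numbers force them to \cite{W}.

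Over function fields, Lysenko gave a geometric form of the first statement \cite[Section~1.2]{Ly}. For a local system $E$ on a curve $X$, he assembles the central values into a complex $CL^d_E$ on the stack $\RCov^d$ of double coverings of $X$ with $d$ branch points. For an irreducible $\on{SL}_2$-local system he identifies $CL_E(X)\otimes CL^d_E$ with the tensor square of a Whittaker coefficient of the theta-lift. For geometric periods in higher rank see \cite{CW}.

The second statement is not visible at the level of sheaves. A nonzero local system on $\RCov^d$ may have trace zero at every $\FF_q$-point, and the question is whether this can happen for all $d$. In this paper we answer it in every rank.

\sssec{General notation} Let $F$ be a global field of characteristic different from $2$, with absolute Galois group $G_F$. A quadratic character is a continuous homomorphism $G_F\to\{\pm1\}$. It is \emph{split} at a set of places if it is trivial on their decomposition groups. Write $\nu$ for the $2$-adic cyclotomic character, and fix a generator of $\ZZ_2(1)$. A cocycle means a continuous $1$-cocycle. We set $[a,b]=aba^{-1}b^{-1}$.

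\ssec{Central values}

Call a cuspidal representation $\pi$ of $\GL_n$ over a function field \emph{symplectic} if its Langlands parameter preserves a nondegenerate alternating form.

\begin{Thm}\label{Th_L}
Let $F$ be a function field of odd characteristic. Let $\pi_1,\ldots,\pi_r$ be unitary cuspidal automorphic representations of general linear groups over $F$, unramified outside a finite set $S$. Let $\chi_0$ be a quadratic character. There are infinitely many quadratic characters $\chi$, agreeing with $\chi_0$ at the places of $S$, such that
$$
L(\tfrac12,\pi_i\otimes\chi)\ne0
$$
for every $i$, except those for which $\pi_i$ is symplectic and $\varepsilon(\frac12,\pi_i\otimes\chi_0)=-1$.
\end{Thm}

For the excluded $i$ the value vanishes for every $\chi$ in the family, so the statement is sharp. An everywhere unramified symplectic representation has root number $1$. So, for an irreducible symplectic local system $E$ of any rank on a curve over $\FF_q$ with $q$ odd, the trace function of $CL^d_E$ on $\RCov^d(\FF_q)$ is nonzero for infinitely many $d$.

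\ssec{Selmer groups}

\sssec{} Now let $F$ be any global field as above. Let $S$ be a nonempty finite set of places containing the archimedean places and those above $2$. Let $V$ be a continuous representation of $G_F$ over a finite extension $E$ of $\QQ_2$, unramified outside $S$, and set $V'=V^*(1)$. Call $V$ \emph{symplectic} if it has a nondegenerate invariant alternating form with values in $E(1)$.

Fix subspaces $\cL_v\subset H^1(F_v,V)$ for $v\in S$. For $\chi$ split at $S$, let $\Sel(V\otimes\chi)$ be the space of classes in $H^1(F,V\otimes\chi)$ which lie in $\cL_v$ at $v\in S$ and are unramified elsewhere. At a prime where $\chi$ ramifies the local cohomology vanishes, so there is no condition. Define $\Sel(V'\otimes\chi)$ using the annihilators $\cL_v^\perp$.

\begin{Thm}\label{Th_Sel}
Let $V_1,\ldots,V_r$ be absolutely irreducible representations as above, each with any local conditions at $S$. Let $P_0\notin S$ be a prime. There is a quadratic character $\chi$, split at $S$ and ramified at $P_0$, such that for every $i$ one of the following holds:
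\begin{itemize}
\item[a)] $\Sel(V_i\otimes\chi)=0$ or $\Sel(V'_i\otimes\chi)=0$;
\item[b)] $V_i$ is symplectic and both spaces have dimension one.
\end{itemize}
\end{Thm}

\begin{Thm}\label{Th_ab}
Let $F$ be a number field, and let $A_1,\ldots,A_r$ be abelian varieties over $F$ with $\on{End}_F(A_i)=\ZZ$. There are infinitely many quadratic characters $\chi$, with prescribed behaviour at finitely many places, such that the $2^\infty$-Selmer group of each twist $A_i^\chi$ has corank at most one. In particular, each $A_i^\chi(F)$ has rank at most one.
\end{Thm}

\begin{Rem}
i) For an elliptic curve, Kramer's formula \cite[Section~2]{MR} shows that the parity of the corank depends only on the behaviour of $\chi$ at the bad, dyadic and archimedean places. If this parity is even, Theorem~\ref{Th_ab} gives twists of rank zero.

\smallskip\noindent
ii) These are existence theorems, and we obtain no density. We do not show that the zero is simple when the root number is $-1$. Over number fields we prove nothing about $L$-values.
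\end{Rem}

\ssec{Earlier work}

\sssec{} For $\GL_2$, non-vanishing of quadratic twists is due to Waldspurger \cite{W} and Friedberg--Hoffstein \cite{FH}. Multiple Dirichlet series also give results for $\GL_3$, see \cite{CD}. In higher rank over function fields, monodromy methods give non-vanishing after an extension of the constant field \cite{Ka,U}. Homological stability describes Selmer groups of twists when the constant field is large \cite{EL}. To our knowledge, Theorem~\ref{Th_L} was not known for general $n$ over a fixed function field, nor Theorem~\ref{Th_ab} without hypotheses on the $2$-torsion.

\sssec{} Mazur and Rubin \cite{MR} lower the $2$-Selmer rank of an elliptic curve one prime at a time. This cannot work in general, since the $2$-Selmer rank can be large for all twists \cite{Kl}. Smith determined the distribution of the $2^\infty$-Selmer corank for all elliptic curves over $\QQ$ \cite{Sm2}. He also treated a wide class of Galois modules over number fields, under hypotheses on their reductions \cite{Sm1}. His results are the closest to Theorem~\ref{Th_Sel}, and they are much more precise where they apply.

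We take from Smith the idea that a mixed difference of high order over a cube of twists is governed by Frobenius elements. The presentations of Galois groups that we use go back to Koch \cite{Ko}, and the symbols that occur are those of R\'edei, read as linking invariants as in \cite{Mo}. The self-linking of a prime is the spin of \cite{FIMR}. The final Cauchy--Schwarz estimate is that of \cite{BNS}.

\section{Strategy of the proof}

\ssec{Reduction to one step}

\sssec{} Let $W$ be a representation of $G_F$ over $\QQ_2$, unramified outside $S\cup\{P_0\}$. Assume that the inertia group at $P_0$ acts by its nontrivial quadratic character. Let $\pr{\ }{\ }$ be an invariant symmetric form on $W$ with values in $\QQ_2(1)$, possibly degenerate. Let $\cL_v\subset H^1(F_v,W)$, $v\in S$, be isotropic for the induced pairing, and define Selmer groups as before. Fix an inertia group at $P_0$. Every class in $H^1(F,W)$ is represented by a unique cocycle vanishing on it. We call this cocycle \emph{normalized}.

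\begin{Pp}\label{Pp_main}
Let $C$ be a normalized cocycle representing a class in $\Sel(W)$. Assume that the form does not vanish identically on the span of the values of $C$. Then there is a quadratic character $\chi$, split at $S\cup\{P_0\}$, with
$$
\dim\Sel(W\otimes\chi)<\dim\Sel(W).
$$
\end{Pp}

\begin{proof}[Proof of Theorem~\ref{Th_Sel}]
Among the characters split at $S$ and ramified at $P_0$, choose $\chi$ so that the Selmer group of $W=\oplus_i(V_i\oplus V_i')\otimes\chi$ has minimal dimension. Add to $S$ the ramified primes of $\chi$ other than $P_0$.

Suppose that a) and b) both fail for some $i$. An alternating isomorphism $\phi:V_i\to V_i'$ is unique up to a scalar, if it exists. So we can choose nonzero normalized Selmer cocycles $c$ for $V_i\otimes\chi$ and $c'$ for $V_i'\otimes\chi$, with $c'\ne\phi c$ for every such $\phi$. Put $C=(c,c')$. The $E$-span of its values is a subrepresentation. It is either the whole sum or the graph of an isomorphism which is not alternating. In both cases the form $((x,x'),(y,y'))\mapsto x'(y)+y'(x)$ is nonzero on it. Compose this form with a suitable linear map $E\to\QQ_2$, and extend it by zero to $W$. Proposition~\ref{Pp_main} now contradicts minimality.
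\end{proof}

\ssec{Plan of the proof of Proposition~\ref{Pp_main}}

\sssec{Step 1} In Sections~\ref{Sect_primes} and \ref{Sect_cocycles} we choose many pairs of primes. Switching the pairs on and off gives characters $\chi_u$, indexed by the vertices $u$ of a cube. We show that $\Sel(W\otimes\chi_u)$ is the kernel of a matrix $A(u)$ whose size does not depend on the number of pairs. Modulo $2^k$, its entries are polynomials in $u$ of degree less than $2k$.

\sssec{Step 2} In Section~\ref{Sect_rec} we use the reciprocity law to define a scalar obstruction $\Phi(u)$ to deforming $C$. If $A(u)\equiv A(0)$ modulo $2^k$ and the Selmer group does not drop, then $\Phi(u)$ is divisible by about $2^{2k}$.

\sssec{Step 3} In Section~\ref{Sect_top} we compute a mixed difference of $\Phi$ of order $2k-1$. It has valuation $k+2$. In Section~\ref{Sect_end} we conclude that $\Phi$ cannot be highly divisible on the whole set where $A(u)\equiv A(0)$.

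The difficulty is that the Chebotarev theorem does not control the interaction of a prime with itself. We remove the lowest such terms by choosing the primes in pairs. The remaining ones gain a factor $2$ because $\Phi$ is the value of a \emph{symmetric} integral form. This is what allows an arbitrary reduction modulo $2$.

\section{Auxiliary primes}\label{Sect_primes}

\ssec{The set-up}

\sssec{} Enlarge $S$, with the unramified condition at the new places, so that $\on{Pic}\cO_{F,S}=0$. Write $\rho$ for the action on $W$. Let $M$ be the $\ZZ_2$-span of the values of $C$; it is $G_F$-stable. Rescale the form so that $\pr MM=\ZZ_2$. Choose a stable lattice $T\subset W$ containing $M$.

Let $L/F$ be the Galois extension cut out by $T/2T$, by $M/2M$ and by the cocycle $C$ modulo $2M$. It is unramified outside $S$. Set $G=\on{Gal}(L/F)$.

For a finite set $\cP$ of primes outside $S\cup\{P_0\}$, let $\Gamma_\cP$ be the Galois group over $F$ of the maximal pro-$2$ extension of $L$ unramified outside $S\cup\{P_0\}\cup\cP$. It is finitely generated. For a finite $\FF_2[G]$-module, its $H^2$ is that of the full Galois group with the same ramification, cf.\ \cite[Section~10.4]{NSW}. Indeed, over this pro-$2$ extension the $2$-parts of the class group and of the Brauer group of the ring of integers outside these places vanish. For $v\in S$, let $D_v$ be the analogous finitely generated quotient of the local Galois group.

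For each prime $P\notin S$ that we use, fix a decomposition group, a generator $\tau_P$ of its pro-$2$ inertia and an arithmetic Frobenius $\lambda_P$. They satisfy the relation
$$
r_P=\lambda_P\tau_P\lambda_P^{-1}\tau_P^{-q_P},
$$
where $q_P$ is the norm of $P$. After raising $\tau_P$ to a unit power, evaluation on $r_P$ computes the local invariant on $H^2(F_P,\mu_{2^\infty})$. Write $\tau_0,\lambda_0$ when $P=P_0$.

\sssec{} A \emph{free group} on a finite set mapping to $G$ will mean the following: take the free profinite group, and replace the kernel of its map to $G$ by the maximal pro-$2$ quotient of that kernel. For the modules we use, a cocycle on such a group is freely determined by its values on the generators, and $H^2$ vanishes.

Choose a free group $\Pi_0$ mapping onto $\Gamma_\emptyset$. Its generators are $\tau_0$, a set of generators of $D_v$ for each $v\in S$, and finitely many other elements. Let $\Pi_v$ be the subgroup generated by the generators attached to $v$. Let $\eta_1,\ldots,\eta_J$ be normal generators of the kernel $N_0$ of $\Pi_0\to\Gamma_\emptyset$. Lift $\lambda_0$ to $\Pi_0$. Fix $g^+,g^-\in\Pi_0$ with $\pr{C(g^+)}{C(g^-)}$ odd.

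Let $\cD$ be the lattice of cocycles $z:\Pi_0\to T$ such that $z(\tau_0)=0$ and each $z|_{\Pi_v}$ descends to $D_v$ with class in $\cL_v$. Then $C\in\cD$. Define $A_0:\cD\to T^J$ by $z\mapsto(z(\eta_j))$.

Fix $e\ge0$ such that $2^e$ kills the torsion of $\on{coker}A_0$, $2^e\pr TT\subset\ZZ_2$ and $2^e(T\cap\QQ_2M)\subset M$. Put
$$
l=e+3,\qquad k=2l+2,\qquad m=4l+3,\qquad K=2m.
$$

\ssec{Linking}

Call a prime $P\notin S\cup\{P_0\}$ \emph{admissible} if $\lambda_P$ and $\tau_0$ have the same action on the maximal abelian extension of $L$ of exponent $2$ unramified outside $S\cup\{P_0\}$. Such a prime splits in $L$. Write $*$ for the involution $g\mapsto g^{-1}$ of $\FF_2[G]$.

\begin{Lm}\label{Lm_link}
To each admissible $P$ one can attach a cocycle $\kappa_P:\Gamma_{\{P\}}\to\FF_2[G]$ with $\kappa_P(\tau_P)=1$, whose class is trivial at $S$ and unramified at $P_0$, so that
$$
\kappa_Q(\lambda_P)=\kappa_P(\lambda_Q)^*
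$$
for all admissible $P,Q$. The augmentation of $\kappa_P$ defines a quadratic character $\chi_P$, split at $S$, and $\chi_P(\lambda_0)$ does not depend on $P$.
\end{Lm}

\begin{proof}
Let $\gP,\gP_0$ be the places of $L$ given by the chosen decomposition groups. By class field theory there is $f_P\in L^*$ with odd valuation exactly at $\gP$, which is a square at all places above $S\cup\{P_0\}$ except $\gP_0$, and a nonsquare at $\gP_0$. Let $\kappa_P$ correspond to its Kummer class under Shapiro's lemma. Then $\chi_P$ is the Kummer character of $N_{L/F}f_P$. The product formula for the Hilbert symbols $(f_P,gf_Q)$ gives the symmetry. For $P=Q$ one applies it to $g\ne1$.
\end{proof}

Set $\sigma_P=\kappa_P(\lambda_P)$, so $\sigma_P^*=\sigma_P$. Replacing $\lambda_P$ by $\lambda_P\tau_P$ if necessary, we assume that $\sigma_P$ has augmentation zero.

\ssec{Pairs of primes}

\sssec{} We adjoin admissible primes two at a time. After $s$ steps we have pairs $b_1,\ldots,b_s$ with union $\cP_s$, and the following data:
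\begin{itemize}
\item the free group $\Pi_s$ on the generators of $\Pi_0$ and the $\tau_P$, $P\in\cP_s$;
\item a surjection $\Pi_s\to\Gamma_s:=\Gamma_{\cP_s}$ with kernel $N_s$, whose restriction to each $\Pi_v$ comes from a decomposition homomorphism $D_v\to\Gamma_s$;
\item elements $\eta_1,\ldots,\eta_J\in N_s$, and lifts $\lambda_P\in\Pi_s$ for $P\in\cP_s\cup\{P_0\}$.
\end{itemize}
These data are compatible with the projection $\Pi_s\to\Pi_{s-1}$ killing the two new generators, and we use the same letters for all $s$. Let $I_s$ be the kernel of this projection. Each $y\in\Pi_s$ is uniquely a product
$$
y=y^{(0)}y^{(1)}\cdots y^{(s)},\qquad y^{(0)}\in\Pi_0,\quad y^{(t)}\in I_t.
$$

Let $U_s$ be the $2K$-th term of the Frattini series of $\ker(\Pi_s\to G)$. It is open. It acts trivially on $T/2^K$, on $M/2^K$ and on their quadratic twists, and every cocycle with values in these modules vanishes on it. For $P\in b_s$ there is a homomorphism
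$$
I_s\to\FF_2[\Pi_{s-1}/U_{s-1}],\qquad i\mapsto i_P,
$$
which sends $g\tau_Pg^{-1}$ to $g$ for $g\in\Pi_{s-1}$ and kills the conjugates of the other generator of the pair.

By a \emph{word} in $\Pi_{s-1}$ we mean either $1$ or a commutator of two conjugates of generators $\tau_Q$, $Q\in\cP_{s-1}$.

\begin{Lm}\label{Lm_pair}
Given either one word $w$, or a list of $2^{|G|}+1$ words, one can choose $b_s=\{P,P'\}$ and the above data with the following properties.
\begin{itemize}
\item[a)] For $Q\in\cP_s$, the cocycle $\kappa_Q$ vanishes on all generators of $\Pi_s$ except $\tau_Q$.
\item[b)] If $Q,Q'\in\cP_s$ lie in different pairs, then $\kappa_Q(\lambda_{Q'})=0$. If $Q,Q'\in b_s$, then $\kappa_Q(\lambda_{Q'})=\sigma_P=\sigma_{P'}$.
\item[c)] For $Q\in b_s$, the image of $\lambda_Q$ in $\Pi_{s-1}$ lies in $\tau_0w_QU_{s-1}$. In the first case $w_P=w_{P'}=w$. In the second case $w_P,w_{P'}$ are two different entries of the list.
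\item[d)] In the first case, $(y^{(s)})_P=(y^{(s)})_{P'}$ whenever $y$ is one of the $\eta_j$ or one of the $\lambda_Q$, $Q\in\cP_{s-1}$.
\end{itemize}
\end{Lm}

\begin{proof}
Choose candidates $Q_1,Q_2,\ldots$ successively by the Chebotarev theorem. In the second case there is one candidate for each entry of the list. Require that $\lambda_{Q_j}$ be congruent to $\tau_0w_{Q_j}$ modulo the image of $U_{s-1}$ in $\Gamma_{s-1}$, and that
$$
\kappa_{Q_i}(\lambda_{Q_j})=\sigma_{Q_i}\qquad(i<j).
$$
These conditions are compatible: the normal subgroup generated by the $\tau_{Q_i}$, $i<j$, maps onto $\prod_{i<j}\FF_2[G]$ under the $\kappa_{Q_i}$, and dies in $\Gamma_{s-1}$. Each candidate is admissible.

Let $\Gamma'$ be the Galois group with all candidates added, and $I'$ the kernel of $\Gamma'\to\Gamma_{s-1}$. Lift the generators of $\Pi_{s-1}$ to $\Gamma'$. Multiplying the lifts by elements of $I'$, and conjugating the decomposition groups at $S$ by elements of $I'$, we make all the new cocycles $\kappa_{Q_j}$ vanish on them. For the generators $\tau_0$ and $\tau_Q$ this holds automatically. By the Frattini argument, these lifts and the $\tau_{Q_j}$ generate $\Gamma'$. Let $\Pi'$ be the free group on them. It maps onto $\Gamma'\times_{\Gamma_{s-1}}\Pi_{s-1}$. So we can lift the old $\eta_j$ and $\lambda_Q$, and choose lifts of the new Frobenius elements satisfying c).

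Attach to a candidate $Q$ the element $\sigma_Q$. In the first case attach also the finitely many elements $(y^{(s)})_Q$ occurring in d), computed in $\Pi'$. The number of possible values depends only on stage $s-1$. With enough candidates, two of them have the same values. Keep these two, and kill the inertia generators of the others. Property b) follows from Lemma~\ref{Lm_link}, since $\kappa_Q(\tau_0w)=0$ for every word $w$ and every $Q\in\cP_{s-1}$.
\end{proof}

A pair obtained in the first case is called \emph{parallel}.

\begin{Lm}\label{Lm_rel}
The elements $\eta_1,\ldots,\eta_J$ and $r_P$, $P\in\cP_s$, normally generate $N_s$.
\end{Lm}

\begin{proof}
Let $H$ be a simple $\FF_2[G]$-module. Let $X_s$ be the space of $\Pi_s$-equivariant homomorphisms $N_s\to H$ killing all $r_P$, $P\in\cP_s$. It contains $X_0$, through the surjection $N_s\to N_0$. Since $N_s$ is pro-$2$, it suffices to show that $X_s=X_0$. Consider the exact sequence
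$$
0\to Z^1(\Gamma_s,H)\to Z^1(\Pi_s,H)\to\Hom_{\Pi_s}(N_s,H)\to H^2(\Gamma_s,H)\to0.
$$
Because of the cocycles $\kappa_P$, the dimension of $Z^1(\Pi_s,H)/Z^1(\Gamma_s,H)$ does not depend on $s$. The classes coming from $X_s$ are locally trivial at $\cP_s$. By the localization sequence in \'etale cohomology (and \cite[II.2.9]{Mi}) they come from $H^2(\Gamma_0,H)$. Hence $\dim X_s\le\dim X_0$.
\end{proof}

\ssec{Chains and strings}\label{Sect_strings}

\sssec{} A \emph{chain based at} $g\in\Pi_0$ is a sequence of parallel pairs $p_0,\ldots,p_{2l}$, chosen in this order. Write $t_j$ for the generator $\tau_P$ of the first prime of $p_j$. Put
$$
h_0=gt_0g^{-1},\qquad h_j=t_{2j}\quad(1\le j\le l).
$$
The word of $p_{2j}$ is $[t_{2j-1},h_{j-1}]$ for $1\le j\le l$. The word of every other pair of the chain is $1$.

\sssec{} Let $n$ be a large integer. Construct $n$ families, each consisting of $2^{|G|}+1$ couples of chains, one based at $g^+$ and one at $g^-$. A couple gives the word $[h_l^+,h_l^-]$. After all chains are constructed, apply the second case of Lemma~\ref{Lm_pair} to the list of words of each family. This gives $n$ \emph{closing pairs}.

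A closing pair $\{P,P'\}$, together with the two chains defining $w_P$, is called a \emph{string}. It consists of $m$ pairs. Pairs in the same position in different strings form a \emph{layer}. So there are $m$ layers of $n$ pairs each. The pairs which belong to no string will never be used for twisting.

From now on $\cP,\Pi,N$ refer to the last stage of the construction.

\section{Approximate cocycles}\label{Sect_cocycles}

\ssec{The matrix $A(u)$}

\sssec{} Attach a variable $u_b\in\{0,1\}$ to each pair $b$ in a string, and set $u_b=0$ for the other pairs. Write $u_P=u_b$ for $P\in b$, and $u_{P_0}=1$. A prime or pair is \emph{present} if its variable is $1$, and \emph{absent} otherwise. Set
$$
\chi_u=\prod_{P\in\cP}\chi_P^{u_P},\qquad\rho_u=\rho\chi_u.
$$
The character $\chi_u$ is split at $S\cup\{P_0\}$. It is trivial on $\Pi_0$ and on every $\lambda_P$. For $P\in\cP$, the operator $\g{P}$ below is congruent to $-1$ modulo $4$ on $T$ and on $M$:
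$$
\gamma_P:=\rho(\lambda_P).
$$

We identify a cocycle on $\Pi$ for $\rho_u$ with its values on the generators. Call it \emph{allowed} for $u$ if its restriction to $\Pi_0$ lies in $\cD$ and it vanishes on $\tau_P$ for all absent $P$. For $P\in\cP\cup\{P_0\}$ put
$$
\ep_P(c)=c(\lambda_P)-\tfrac12(1-\gamma_P)\,c(\tau_P).
$$
For an allowed cocycle one has $c(r_P)=2u_P\,\ep_P(c)$.

\sssec{Weights} Declare some of the pairs \emph{active}, and \emph{freeze} the other variables at fixed values. A function of the active variables with values in a lattice has a unique expansion $f=\sum_If_Iu_I$ in squarefree monomials. Say that $f$ has \emph{weight} $\ge d$ if
$$
2\on{ord}_2(f_I)-|I|\ge d\qquad\text{for all }I.
$$
Weights add under products. An active variable has weight $-1$, and the number $2$ has weight $2$. A product of two monomials with a common variable gains at least $1$ over the sum of their weights.

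Say that $f$ has \emph{slope one} if $2^{|I|}$ divides $f_I$ for all $I$. Such an $f$ has weight $\ge0$, and weight $\ge1$ if its constant term is even. Changing a frozen variable changes a function which has slope one in all the variables by twice a function of slope one.

For $y\in\Pi$, the value $c(y)$ is a linear combination of the values of $c$ on the generators. The coefficients are limits of sums of terms $\pm\rho_u(g)$, so they have slope one. By Lemma~\ref{Lm_pair} a), the coefficient of $c(\tau_P)$ is congruent to $\kappa_P(y)$ modulo $2$.

\begin{Lm}\label{Lm_solve}
For each $z\in\cD$ and each $u$ there is a unique allowed cocycle $c_{z,u}$ which extends $z$ and vanishes on all $r_P$, $P\in\cP$. For any choice of active pairs its values have weight $\ge0$. For $z=C$ they lie in $M$ and have weight $\ge0$ in $M$.
\end{Lm}

\begin{proof}
The unknowns $x_P=c(\tau_P)$ must satisfy
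\begin{equation}\label{vertex}
\tfrac12(1-\gamma_P)\,x_P=u_P\,c(\lambda_P).
\end{equation}
In $c(\lambda_P)$, the contribution of $z$ has even constant term, because $z(\tau_0)=0$. The coefficient of $x_Q$ also has even constant term when $Q$ lies in another pair. So these terms have weight $\ge0$ after multiplication by $u_P$. In the terms coming from the pair of $P$ we may drop the factor $u_P$ without changing the solutions.

The system then reads $x=x^0+\alpha x$, where $x^0$ and $\alpha$ have weight $\ge0$. Modulo $2$, the matrix $\alpha$ is block diagonal with blocks $\left(\begin{smallmatrix}\sigma&\sigma\\\sigma&\sigma\end{smallmatrix}\right)$. Hence $\alpha^2$ is even, and $x=\sum_j\alpha^jx^0$.
\end{proof}

\sssec{} Define $A(u):\cD\to T^J$ by $A(u)z=(c_{z,u}(\eta_j))_j$. Then $A(0)=A_0$, and the entries of $A(u)$ have weight $\ge0$. By Lemma~\ref{Lm_rel}, $c_{z,u}$ descends to $\Gamma_\cP$ if and only if $A(u)z=0$. Therefore
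\begin{equation}\label{kernel}
\Sel(W\otimes\chi_u)\simeq\ker A(u)\otimes\QQ_2.
\end{equation}
Write $c_u=c_{C,u}$.

\ssec{Leading terms}

In this subsection at most $m$ pairs are active, and all closing pairs are frozen. Multiples of $2^K$ then have weight $\ge3m$ and can be ignored.

\begin{Lm}\label{Lm_contr}
Let $d\in\{0,1\}$. Let $c$ be a family of allowed cocycles with values in $M$, equal to $C$ on $\Pi_0$, such that all $x_Q=c(\tau_Q)$ have weight $\ge d$. Let $b_s=\{P,P'\}$ and $i\in I_s$.
\begin{itemize}
\item[i)] If $\kappa_P(i)=\kappa_{P'}(i)=0$, then $c(i)$ has weight $\ge d+1$.
\item[ii)] If $\kappa_P(i)=\kappa_{P'}(i)=\sigma$, then $c(i)-\sigma(x_P+x_{P'})$ is a multiple of $u_P$ of weight $\ge d+1$. Here $\sigma$ acts through any lift to $\ZZ[\Pi_0]$.
\end{itemize}
Both bounds improve to $d+2$ if $b_s$ is frozen and $x_P,x_{P'}$ have weight $\ge d+1$. The bound in i) also improves to $d+2$ if $i_P=i_{P'}$ and $x_P+x_{P'}$ has weight $\ge d+1$.
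\end{Lm}

\begin{proof}
For every $g\in\Pi$, the value $c(g)$ differs from the constant $C(g^{(0)})$ by a term of weight $\ge d$. Let $\cM$ be the module of multiples of $u_P$ of weight $\ge d$. For $Q\in b_s$,
$$
c(g\tau_Qg^{-1})=\rho_u(g)x_Q+2u_P\,c(g)\in\cM.
$$
The group $I_s$ acts by signs, so $c$ induces a homomorphism $I_s\to\cM/2\cM$. Lift $i_Q$ to $\ZZ[\Pi_{s-1}]$, and extend $\rho_u$ and $c$ linearly. Then
$$
c(i)\equiv\sum_{Q\in b_s}\bigl(\rho_u(i_Q)x_Q+2u_P\,c(i_Q)\bigr)\pmod{2\cM}.
$$
The image of $i_Q$ in $\FF_2[G]$ is $\kappa_Q(i)$. If it vanishes, then $\rho_u(i_Q)$ has weight $\ge1$. Also $c(i_Q)$ has weight $\ge d$, because $C$ modulo $2$ factors through $G$. This gives i), and its improvement for frozen pairs. If $i_P=i_{P'}$, the sum equals $\rho_u(i_P)(x_P+x_{P'})+4u_Pc(i_P)$, which gives the other improvement. For ii), subtract the lift of $\sigma$ from both $i_Q$. This changes the sum by $\sigma(x_P+x_{P'})+4u_PC(\sigma)$.
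\end{proof}

\begin{Pp}\label{Pp_lead}
Let $c=c_u$ and $x_P=c(\tau_P)$.
\begin{itemize}
\item[i)] All $x_P$ have weight $\ge1$. Suppose that $P$ lies in the pair $p_{2j}$, $j\ge1$, of a chain based at $g$, and that $p_0,\ldots,p_{2j}$ are all active. Then
$$
x_P\equiv2^{j+1}u_{p_0}\cdots u_{p_{2j}}\,C(g)
$$
modulo weight $\ge2$. All other $x_P$ have weight $\ge2$.
\item[ii)] If $\{P,P'\}$ is frozen and present, then modulo weight $\ge3$
$$
x_P\equiv c(w_P)+\sigma_P\bigl(c(w_P)+c(w_{P'})\bigr).
$$
\item[iii)] For every $y\in N$, the value $c(y)$ has weight $\ge3$.
\end{itemize}
\end{Pp}

\begin{proof}
Assume that all $x_P$ have weight $\ge d$, with $d\in\{0,1\}$. For $d=0$ this is Lemma~\ref{Lm_solve}. If $h,h'$ are conjugates of generators $\tau_Q$, then
\begin{equation}\label{comm}
c([h,h'])=(\chi_u(h)-1)\,c(h')-(\chi_u(h')-1)\,c(h).
\end{equation}
So every $c(w_P)$ has weight $\ge d+1$. For $P\in b_s$, Lemma~\ref{Lm_pair} c) gives, up to multiples of $2^K$,
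$$
c(\lambda_P)=-c(w_P)-c(\lambda_P^{(s)})+\sum_{t>s}\beta_t\,c(\lambda_P^{(t)}),
$$
with coefficients $\beta_t$ of slope one. Lemma~\ref{Lm_contr} ii) applies to the second term, and Lemma~\ref{Lm_contr} i) to the terms with $t>s$.

Suppose that $b_s$ is frozen and present. Then (\ref{vertex}) gives $x_P\equiv\sigma_P(x_P+x_{P'})$ modulo weight $\ge d+1$, and similarly for $P'$. Adding the two congruences, we see that $x_P+x_{P'}$ has weight $\ge d+1$. Hence so do $x_P$ and $x_{P'}$.

Next we claim that for an active pair $b_s$
\begin{equation}\label{parallel}
x_P\equiv x_{P'}\equiv u_P\,c(w_P)\quad\text{modulo weight}\ge d+1.
\end{equation}
In particular $x_P+x_{P'}$ has weight $\ge d+1$. We use descending induction on $s$. Active pairs are parallel. So Lemma~\ref{Lm_pair} d) and the improved bounds show that each $c(\lambda_P^{(t)})$ with $t>s$ has weight $\ge d+2$. Thus $x_P\equiv u_Pc(w_P)+\sigma_P(x_P+x_{P'})$, and similarly for $P'$. Adding the two congruences proves the claim.

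Now go up a chain. By (\ref{parallel}), the values $x_P$ on $p_0$ and on the odd pairs have weight $\ge d+1$. We have $c(h_0)=\rho(g)c(t_0)+2u_{p_0}C(g)$. By (\ref{comm}) and (\ref{parallel}), for an active pair $p_{2j}$
$$
c(h_j)\equiv2u_{p_{2j}}u_{p_{2j-1}}\,c(h_{j-1})\quad\text{modulo weight}\ge d+1.
$$
For $d=0$ this shows that all $x_P$ have weight $\ge1$. Repeating the argument with $d=1$ gives i).

For $d=1$, the terms $c(y^{(t)})$ with $y=\eta_j$, $t\ge1$, or with $y=\lambda_P$, $t>s$, have weight $\ge3$. Together with the improved bound in Lemma~\ref{Lm_contr} ii), this gives ii). Since $C(\eta_j^{(0)})=0$, it also gives iii) for $y=\eta_j$. The general case follows from Lemma~\ref{Lm_rel}.
\end{proof}

\section{The reciprocity law and a symmetric form}\label{Sect_rec}

\ssec{An identity among the relations}

\sssec{} For $v\in S$, choose $r_v\in\ker(\Pi_v\to D_v)$ such that evaluation on $r_v$ computes the local invariant of equivariant homomorphisms from this kernel to $\mu_{2^\infty}$. It exists by Pontryagin duality. Let $r$ be the product of the $r_v$, $v\in S\cup\{P_0\}\cup\cP$, in a fixed order.

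By global reciprocity, every equivariant homomorphism $N\to\mu_{2^\infty}$ kills $r$. So $r$ lies in the closed subgroup generated by the elements $g\xi g^{-1}\xi^{-\nu(g)}$, with $g\in\Pi$ and $\xi\in N$. We may therefore write, as accurately as we wish,
\begin{equation}\label{identity}
r=\prod_j\xi_j'\,\xi_j^{-\nu(g_j)},\qquad\xi_j'=g_j\xi_jg_j^{-1},\quad\xi_j\in N,\quad g_j\in\Pi,
\end{equation}
with a finite product. Choose the approximation so that all errors below are divisible by $2^{4m}$, for all $u$ and all cocycles with values in $T$. Such errors play no role, and we omit them.

For cocycles $c,c'$ for $\rho_u$, set
$$
\cS^1_u(c,c')=\sum_j\pr{c(g_j)}{c'(\xi_j')}-\sum_{P\in\cP}\pr{c(\tau_P)}{\ep_P(c')}.
$$
As a bilinear form in the values on the generators, it has entries of slope one. Put $\omega(y,y')=\pr{c(y)}{c'(y')}-\pr{c(y')}{c'(y)}$. Let $\zeta_1,\zeta_2,\ldots$ be the sequence of factors $\xi_1',\xi_1^{-\nu(g_1)},\ldots$ in (\ref{identity}), and define
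$$
\Omega_1=\tfrac12\sum_{a<a'}\omega(\zeta_a,\zeta_{a'}),\qquad\Omega_2=\tfrac12\sum_{v<v'}\omega(r_v,r_{v'}).
$$

\begin{Lm}\label{Lm_skew}
For allowed $c,c'$ one has $\cS^1_u(c,c')-\cS^1_u(c',c)=\Omega_2-\Omega_1$.
\end{Lm}

\begin{proof}
Since $\Pi$ is free, there is a function $\psi:\Pi\to\QQ_2$, with any prescribed values on the generators, such that
\begin{equation}\label{psi}
\psi(gh)=\psi(g)+\nu(g)\psi(h)+\pr{c(g)}{\rho_u(g)c'(h)}.
\end{equation}
On $N$ put $\psi^\circ(y)=\psi(y)-\frac12\pr{c(y)}{c'(y)}$. For $y,y'\in N$ and $g\in\Pi$, formula (\ref{psi}) gives
$$
\psi^\circ(yy')=\psi^\circ(y)+\psi^\circ(y')+\tfrac12\omega(y,y'),\qquad
\psi^\circ(gyg^{-1})=\nu(g)\psi^\circ(y)+\omega(g,gyg^{-1}).
$$
Evaluating on (\ref{identity}), we get
$$
\sum_v\psi^\circ(r_v)+\Omega_2=\sum_j\omega(g_j,\xi_j')+\Omega_1.
$$

It remains to compute the local terms. For $v\in S$, the number $\psi^\circ(r_v)$ is, up to sign, the local invariant of the cup product of $c$ and $c'$. It vanishes because $\cL_v$ is isotropic. For an absent prime, $\psi^\circ(r_P)=0$.

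Let $P$ be present. Write $\tau,\lambda,q$ for $\tau_P,\lambda_P,q_P$. Write $x,\ep$ for $c(\tau),\ep_P(c)$, and use primes for $c'$. Then $c(\lambda\tau\lambda^{-1})=x+2\ep$, and
\begin{align*}
\psi(\lambda\tau\lambda^{-1})&=q\psi(\tau)+\pr{c(\lambda)}{\gamma_Px'}+\pr{x+2\ep}{c'(\lambda)},\\
\psi(\tau^{-q})&=-q\psi(\tau)+\tfrac{q+1}2\pr x{x'}.
\end{align*}
Using $\pr{\gamma_Px}{\gamma_Px'}=q\pr x{x'}$, we obtain
\begin{equation}\label{local}
\psi(r_P)=\pr x{\ep'}-\pr\ep{x'}+2\pr\ep{\ep'}.
\end{equation}
So $\psi^\circ(r_P)=\pr x{\ep'}-\pr\ep{x'}$. For $P=P_0$ this is zero.
\end{proof}

\begin{Lm}\label{Lm_sym}
There is a form $\cS_u=\cS^1_u+\beta_1+\beta_2$ on cocycles with values in $M$, symmetric on allowed cocycles, with the following properties.
\begin{itemize}
\item[i)] $\beta_1$ is bilinear in the values $c(\xi_j)$, $c'(\xi_j)$. Its entries have weight $\ge0$, and changing a frozen variable changes them by terms of weight $\ge1$.
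\item[ii)] $2\beta_2$ is bilinear in the values $c(r_P)$, $c'(r_P)$, $P\in\cP\cup\{P_0\}$, with constant integral entries.
\item[iii)] In terms of the values on the generators, the entries of $2\cS_u$ have slope one.
\end{itemize}
\end{Lm}

\begin{proof}
Let $\ell:M\to\ZZ_2$ be a linear form lifting $x\mapsto\pr xx$ modulo $2$. Then there is an integral bilinear form $\theta$ with
$$
\pr xy=\theta(x,y)+\theta(y,x)+\ell(x)\ell(y).
$$

Regard the $c(\xi_j)\in M$ as independent variables, with $c(\xi_j')=\rho_u(g_j)c(\xi_j)$. Put $\partial=\sum_ac(\zeta_a)=\sum_j(\rho_u(g_j)-\nu(g_j))c(\xi_j)$, and define $\partial'$ likewise. The form
$$
\Omega_1+\tfrac12\pr\partial{\partial'}=\sum_{a<a'}\pr{c(\zeta_a)}{c'(\zeta_{a'})}+\sum_j\frac{\nu(g_j)+\nu(g_j)^2}2\pr{c(\xi_j)}{c'(\xi_j)}
$$
has integral entries of slope one. Consider the skew-symmetric form
$$
\Omega_1'=\Omega_1+\tfrac12\bigl(\theta(\partial,\partial')-\theta(\partial',\partial)\bigr).
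$$
It is the sum of $-\frac12\ell(\partial)\ell(\partial')$ and of a form with integral entries of slope one. Since $\ell$ is invariant modulo $2$, the coefficients of $\ell(\partial)$ have slope one and even constant term. So the entries of $\Omega_1'$ have the properties stated in i), and twice these entries have slope one.

Let $\beta_1$ be the strictly upper triangular part of $\Omega_1'$ in a fixed basis. Then $\beta_1(c,c')-\beta_1(c',c)=\Omega_1'$. For allowed cocycles $\partial=c(r)=\sum_Pc(r_P)$. Put
$$
\beta_2(c,c')=-\tfrac12\,\theta(c(r),c'(r))-\tfrac12\sum_{P<P'}\pr{c(r_P)}{c'(r_{P'})}.
$$
The antisymmetrization of $\beta_1+\beta_2$ is $\Omega_1-\Omega_2$. Now apply Lemma~\ref{Lm_skew}.
\end{proof}

\ssec{The obstruction}

Define
$$
\Phi(u)=\cS_u(c_u,c_u),\qquad Z=\{u\mid A(u)\equiv A_0\bmod2^k\}.
$$

\begin{Lm}\label{Lm_small}
Let $u\in Z$, and assume that $\dim\Sel(W\otimes\chi_u)\ge\dim\Sel(W)$. Then $\Phi(u)\equiv0$ modulo $2^{2l+5}$.
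\end{Lm}

\begin{proof}
Put $A_0$ in Smith normal form. Since $k>e$, the block of $A(u)$ corresponding to the nonzero elementary divisors is invertible, and its inverse has denominator at most $2^e$. By (\ref{kernel}) and the assumption, $A(u)$ has the same rank as $A_0$. As $A_0C=0$, there is $z\in\ker A(u)$ with $z\equiv C$ modulo $2^{k-e}\cD$.

The cocycle $\tilde c=c_{z,u}$ vanishes on $N$, and $\ep_P(\tilde c)=0$ for all present $P$. So $\cS^1_u(c_u,\tilde c)=0$, and Lemma~\ref{Lm_skew} gives $\cS^1_u(\tilde c,c_u)=0$. Therefore
$$
\cS^1_u(c_u,c_u)=\sum_j\pr{(c_u-\tilde c)(g_j)}{c_u(\xi_j')}.
$$
Here $c_u-\tilde c$ has values in $2^{k-e}T$. By Lemma~\ref{Lm_rel}, $c_u(N)\subset2^kT$. So this sum is divisible by $2^{2k-2e}$. Since $c_u(N)\subset2^{k-e}M$, the terms $\beta_1$ and $\beta_2$ are divisible by $2^{2k-2e-1}$. Finally $2k-2e-1\ge2l+5$.
\end{proof}

\ssec{Switching on a closing pair}

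Let $b_*$ be a closing pair, and assume that all later pairs are absent. Write $\Delta$ for the change of a quantity when $u_{b_*}$ passes from $0$ to $1$, the values of the cocycles on the generators being kept fixed. Say that a cocycle with values in $M$ is \emph{supported at} $P$ if it vanishes on all generators except $\tau_P$.

\begin{Lm}\label{Lm_close}
Let $a'$ be supported at a present prime chosen before $b_*$. Let $a$ be either equal to $C$ on $\Pi_0$ and zero on all $\tau_P$, or supported at a present prime in another pair chosen before $b_*$. For $P\in b_*$ write $w_P=[h_P^+,h_P^-]$. Then
$$
\Delta\cS^1(a,a')\equiv2\sum_{P\in b_*}\Bigl(\pr{a(h_P^+)}{a'(h_P^-)}+\pr{a(h_P^-)}{a'(h_P^+)}\Bigr)\pmod4.
$$
\end{Lm}

\begin{proof}
Let $\Gamma$ be the Galois group at the stage preceding $b_*$. Modulo $2$, the cocycles $a,a'$ are $C$ or multiples of some $\kappa_Q$, so they descend to $\Gamma$. Their cup product is locally trivial everywhere. Indeed, at $S$ the class of $a'$ is trivial. At a prime where one of them ramifies, the other is trivial by Lemma~\ref{Lm_pair} b) or because the prime splits in $L$. Elsewhere both are unramified. Since $\on{Pic}\cO_{F,S}=0$, the cup product vanishes in $H^2(\Gamma,\FF_2)$. So there is $\bar\psi:\Gamma\to\FF_2$ satisfying (\ref{psi}) for $a,a'$ modulo $2$.

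Let $\chi$ be the character of the pair $b_*$, and let $a'_+$ be the cocycle for $\rho_u\chi$ with the same values on the generators as $a'$. Let $\psi$ solve (\ref{psi}) for $(a,a')$. Let $\psi_+$ solve it for $(a,a_+')$, with $\nu$ and $\rho_u$ replaced by $\nu\chi$ and $\rho_u\chi$. Give both the same values on the generators, lifting those of $\bar\psi$, and zero on $\tau_P$ for $P\in b_*$.

All of $a,a',a'_+,\psi,\psi_+$ are even on $N$. So $\psi_+$ is a homomorphism on $N$ modulo $4$, and (\ref{identity}) gives
$$
\sum_v\psi_+(r_v)\equiv\sum_j\bigl(\pr{a(g_j)}{a'_+(\xi_j')}-\pr{a(\xi_j')}{a'_+(g_j)}\bigr)\pmod4.
$$
The same holds for $\psi$ and $a'$. Subtracting, and using $a_+'\equiv a'$ modulo $2$, we get
$$
\sum_v(\psi_+-\psi)(r_v)\equiv\Delta\sum_j\pr{a(g_j)}{a'(\xi_j')}\pmod4.
$$

On the left, the places of $S$ and the absent primes outside $b_*$ contribute $0$. At a present prime $P\notin b_*$, the character $\chi$ is trivial, and (\ref{local}) gives the contribution $\pr{a(\tau_P)}{\Delta\ep_P(a')}$ modulo $4$. For $P\in b_*$, formula (\ref{psi}) gives $\psi(r_P)=0$ and $\psi_+(r_P)=2\psi_+(\lambda_P)$. Hence
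$$
\Delta\cS^1(a,a')\equiv2\sum_{P\in b_*}\bar\psi(\lambda_P)\pmod4.
$$

By Lemma~\ref{Lm_pair} c), $\bar\psi(\lambda_P)=\bar\psi(\tau_0)+\bar\psi(w_P)$. The two terms $\bar\psi(\tau_0)$ cancel. Formula (\ref{psi}) evaluates $\bar\psi$ on the commutator $w_P$ as stated.
\end{proof}

\section{The top coefficient}\label{Sect_top}

\ssec{} Choose one pair in each of the $m$ layers, and let $b_*$ be the chosen closing pair. Freeze all the other pairs arbitrarily, except that the closing pairs later than $b_*$ are absent.

\begin{Pp}\label{Pp_top}
The $m$-fold mixed difference of $\Phi$ in the chosen variables is congruent modulo $2^{2l+5}$ to $2^{2l+4}$ if the chosen pairs form a string, and to $0$ otherwise.
\end{Pp}

\begin{proof}
Let the $4l+2$ chosen pairs other than $b_*$ be active. We must compute the coefficient in $\Delta\Phi$ of the product of all active variables. Call a function \emph{negligible} if this coefficient is divisible by $2^{2l+5}$. Every function of weight $\ge7$ is negligible.

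Let $c$ be the solution $c_u$ with $b_*$ absent, and let $c+\delta$ be the solution with $b_*$ present, both viewed as values on the generators. A superscript $+$ means that $b_*$ is present. By symmetry,
\begin{equation}\label{three}
\Delta\Phi=2\cS^+(\delta,c)+\cS^+(\delta,\delta)+\Delta\cS(c,c).
\end{equation}

\Step 1 We collect some estimates. A \emph{piece} is a monomial $u_I$ times a constant cocycle supported at one prime $P$, where $P$ is either frozen and present, or active with its variable in $I$. Expanding in monomials, $\delta$ is a sum of pieces. Likewise $c$ is the sum of pieces and of $C$, which we extend by zero on the $\tau_P$. All these are allowed.

The pieces of $c$ have weight $\ge1$ and those of $\delta$ have weight $\ge2$, by Proposition~\ref{Pp_lead} i). By Proposition~\ref{Pp_lead} ii), the pieces of $\delta$ at frozen pairs other than $b_*$ have weight $\ge3$.

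For $P\in b_*$, formula (\ref{comm}) shows that $c(w_P)$ is divisible by the variables of the two pairs occurring in $w_P$. If these are not both active, $c(w_P)$ has weight $\ge3$. For the second prime of $b_*$ it is zero. By Proposition~\ref{Pp_lead} ii) and Lemma~\ref{Lm_contr} we get:
\begin{itemize}
\item[$(*)$] For $P\in b_*$, both $\delta(\tau_P)$ and $\ep_P(c^+)$ have weight $\ge2$, and all their monomials of weight exactly $2$ have a common variable.
\end{itemize}

Let $a$ be a piece of weight $\ge d$. By Lemma~\ref{Lm_pair} b), $\ep_Q(a)$ has weight $\ge d+1$ for $Q\in\cP$ outside the pair of $a$. The values of $a$ on $N$ have weight $\ge d+1$. The values $a(r_Q)=2u_Q\ep_Q(a)$ have weight $\ge d+2$, for all $Q\in\cP\cup\{P_0\}$.

Apply Lemma~\ref{Lm_contr} to $C$, with $d=1$. It shows that $C(\lambda_Q)$, $Q\in\cP$, and the values of $C$ on $N$ have weight $\ge2$. Also $C(\lambda_0)$ has weight $\ge1$. So all $C(r_Q)$ have weight $\ge3$.

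Finally, let $a$ be $C$ or a piece of $c$. Then $\Delta a(y)$ has weight $\ge3$ for $y\in N$ and for $y=\lambda_Q$, $Q\in\cP-b_*$. For a piece this follows from slope one. For $C$ it is the frozen case of Lemma~\ref{Lm_contr} i). It follows that $\Delta a(r_Q)$ has weight $\ge4$ for all $Q\in\cP\cup\{P_0\}$.

\Step 2 We show that the first term of (\ref{three}) is negligible. By Proposition~\ref{Pp_lead} iii) and Step 1, the values of $c^+$ on $N$ have weight $\ge3$. So the terms $\pr{\delta(g_j)}{c^+(\xi_j')}$ have weight $\ge5$. For $P\notin b_*$ we have $u_P\ep_P(c)=0$. Hence $\pr{\delta(\tau_P)}{\ep_P(c^+)}=\pr{\delta(\tau_P)}{\Delta\ep_P(c)}$ has weight $\ge5$. For $P\in b_*$ the same bound follows from $(*)$. The terms $\beta_1$ and $\beta_2$ have weights $\ge3+3$ and $\ge-2+4+3$. So $2\cS^+(\delta,c)$ has weight $\ge7$.

\Step 3 Expand the other two terms of (\ref{three}) in $C$ and the pieces. Consider a diagonal term $\cS(a,a)$ or $\cS^+(a,a)$, where $a$ has monomial $u_I$. The square of the coefficient of $a$ is divisible by $2^{|I|}$. By Lemma~\ref{Lm_sym} iii), the top coefficient of this term is divisible by $2^{4l+1}$. So it is negligible.

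By symmetry, the other terms occur twice. It therefore suffices to compute them modulo weight $\ge5$.

Let $a,a'$ be pieces of $\delta$. As in Step 2, every term of $\cS^+(a,a')$ has weight $\ge5$, except possibly $\pr{a(\tau_P)}{\ep_P(a')}$ when $a$ and $a'$ have weight exactly $2$ and are supported in the same pair. This pair is then active or equal to $b_*$. In both cases the two monomials have a common variable, so the weight is again $\ge5$. Thus $\cS^+(\delta,\delta)$ is negligible.

\Step 4 Let $a,a'$ be two different summands of $c$, with $a'$ a piece. By Step 1 and Lemma~\ref{Lm_sym}, $\Delta\beta_1(a,a')$ has weight $\ge\min(1+2+2,\,3+2)$, and $\Delta\beta_2(a,a')$ has weight $\ge-2+4+3$. It remains to consider $\Delta\cS^1(a,a')$. The entries of $\Delta\cS^1$ are twice polynomials of slope one. Their constant terms modulo $4$ are given by Lemma~\ref{Lm_close}, applied with all active pairs present.

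Let $a=C$. Since $C(h_P^\pm)=0$, the constant term is divisible by $4$, and so it contributes weight $\ge5$. The other terms contribute weight $\ge5$ if $a'$ has weight $\ge2$. If $a'$ has weight exactly $1$, it involves the variables of one chain only. The $2l+1$ variables in the layers of the other chain must then come from the entries of $\Delta\cS^1$. So the top coefficient has weight $\ge2+(2l+1)+1\ge5$.

Let $a,a'$ both be pieces. Their contribution to the top coefficient has weight $\ge5$, unless both have weight exactly $1$ and their monomials are disjoint and contain all active variables. By Proposition~\ref{Pp_lead} i), they are then supported at the last pairs of two entirely active chains. Their coefficients are $2^{l+1}C(g^+)$ and $2^{l+1}C(g^-)$ modulo $2^{l+2}$.

By Lemma~\ref{Lm_close}, such a term contributes only if these two chains belong to the string of $b_*$. In that case exactly one unordered pair of pieces contributes, namely the one supported at $h_l^+$ and $h_l^-$. Counting it twice, we get
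$$
2\cdot2\cdot2^{2l+2}\pr{C(g^+)}{C(g^-)}\equiv2^{2l+4}\pmod{2^{2l+5}}.\qedhere
$$
\end{proof}

\section{End of the proofs}\label{Sect_end}

\ssec{Proof of Proposition~\ref{Pp_main}}

\sssec{} Suppose that no $\chi_u$ lowers the dimension of the Selmer group. Put
$$
\varphi(u)=\exp\bigl(2\pi i\,\Phi(u)/2^{2l+5}\bigr).
$$
By Lemma~\ref{Lm_small}, $\varphi=1$ on $Z$. We bound the density of $Z$ in $\{0,1\}^{mn}$ in two ways.

\sssec{} The entries of $A(u)-A_0$ have weight $\ge0$ with all pairs active. So modulo $2^k$ they are integral polynomials of degree less than $2k$. Their number does not depend on $n$. The $j$-th binary digit of such a polynomial $f$ is $\binom f{2^j}$ modulo $2$, which has degree at most $2^j\cdot2k$. Hence the indicator function of $Z$ is a polynomial over $\FF_2$ of degree at most $D$, with $D$ independent of $n$. It is nonzero, since $0\in Z$. So $Z$ has density at least $2^{-D}$.

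\sssec{} Write $u=(u_1,\ldots,u_m)$ according to the layers, with $u_i=(u_{i,j})_j\in\{0,1\}^n$, where $j$ numbers the strings. For two points $u,u'$, consider the alternating sum over the $2^m$ points whose $i$-th component is $u_i$ or $u_i'$.

In each layer, pass from $u_i$ to $u_i'$ by changing one variable at a time. In the closing layer do this through $0$: switch the pairs off starting with the latest, and then on starting with the earliest. This expresses the alternating sum through mixed differences of the kind considered in Proposition~\ref{Pp_top}. So the alternating sum of $\Phi$ is congruent to
$$
2^{2l+4}\sum_{j=1}^n\prod_{i=1}^m(u_{i,j}-u'_{i,j})\pmod{2^{2l+5}}.
$$
The alternating sum of $A$ vanishes modulo $2^k$, because its entries have weight $\ge0$ and $m=2k-1$.

Let $\vartheta$ be any character of the additive group of matrices modulo $2^k$. Applying the Cauchy--Schwarz inequality once in each layer, we get
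$$
\Bigl|\mathop{\mathbb E}_u\,\varphi(u)\,\vartheta(A(u)-A_0)\Bigr|^{2^m}\le\mathop{\mathbb E}_{u,u'}\,(-1)^{\sum_j\prod_i(u_{i,j}-u'_{i,j})}=(1-2^{1-m})^n.
$$
Now average over $\vartheta$. Since $\varphi=1$ on $Z$, the density of $Z$ is at most $(1-2^{1-m})^{n/2^m}$. For large $n$ this contradicts the lower bound. Proposition~\ref{Pp_main}, and with it Theorem~\ref{Th_Sel}, is proved. \qed

\ssec{Proof of Theorem~\ref{Th_L}}

\sssec{} Enlarge $S$ so that it is nonempty and contains the ramified places of $\chi_0$. Replacing $\pi_i$ by $\pi_i\otimes\chi_0$, we look for $\chi$ split at $S$.

Let $X$ be the curve of $F$, let $\bar X$ be its base change to the algebraic closure of the constant field, and fix an isomorphism $\mathbb C\simeq\bar\QQ_2$. By \cite{La}, $\pi_i$ corresponds to an irreducible Weil sheaf, with the same local factors at all places. Twist it by half a Tate twist, and call the result $V_i$. For $\chi$ ramified somewhere outside $S$, the sheaf $V_i\otimes\chi$ has no geometric invariants or coinvariants, and
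$$
L(\tfrac12,\pi_i\otimes\chi)=\det(1-\on{Fr}\mid H_{i,\chi}),\qquad H_{i,\chi}=H^1(\bar X,j_*(V_i\otimes\chi)).
$$

The sheaf $V_i$ is a twist $V_i^0\otimes z^{\deg}$, where $V_i^0$ is a Galois representation over a finite extension of $\QQ_2$. If $z$ is not a $2$-adic unit, then no eigenvalue of $\on{Fr}$ is a unit, and the central value never vanishes. So we may assume that every $V_i$ is a Galois representation.

\sssec{} Take the unramified local conditions at $S$. They are annihilated exactly by the unramified conditions for $V_i'$. Then $\Sel(V_i\otimes\chi)$ is the kernel of $1-\on{Fr}$ on $H_{i,\chi}$. By Poincar\'e duality, $\Sel(V_i'\otimes\chi)$ is dual to the cokernel. So the two spaces have the same dimension.

Choose $\chi$ by Theorem~\ref{Th_Sel}. In case a) the central value is nonzero. In case b), $\pi_i$ is symplectic, and $\on{Fr}$ is an orthogonal transformation with a single Jordan block for the eigenvalue $1$. Such a block has odd size. So the order of vanishing is odd, and $\varepsilon(\frac12,\pi_i\otimes\chi)=-1$.

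For a symplectic $\pi_i$ of rank $n_i$ and $v\notin S$, the local root number of $\pi_i\otimes\chi$ is $\chi_v(-1)^{n_i/2}$. By the product formula, the global root number depends only on the components of $\chi$ at $S$. So case b) occurs only for the excluded indices. As $P_0$ is arbitrary, we get infinitely many $\chi$. \qed

\ssec{Proof of Theorem~\ref{Th_ab}}

After a preliminary twist, we look for $\chi$ split at a finite set $S$ containing the archimedean, dyadic and bad places. By Faltings \cite{Fa}, the rational Tate module $V_2(A_i)$ is absolutely irreducible. Take for $\cL_v$ the image of the Kummer map. A polarization identifies $V_2(A_i)$ with $V_2(A_i)'$, and $\cL_v$ with $\cL_v^\perp$. So the two Selmer groups of Theorem~\ref{Th_Sel} are isomorphic. Their dimension is the corank of the $2^\infty$-Selmer group of $A_i^\chi$. It is at most one in both cases a) and b). Varying $P_0$ gives infinitely many $\chi$. \qed

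\end{document}
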